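\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ot}{\otimes}
\newcommand{\ov}{\overline}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}

\title{Massey products and the classification of elliptic face models with a simple pole}
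\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the skew-invertible solutions of the quantum Yang-Baxter equation of face type
that live on an elliptic curve and have one simple pole. The graph of heights and the
dimensions of the edge spaces are arbitrary. No weight decomposition, quasi-classical limit,
unitarity or difference property is assumed. Every such solution is the sum of a triple
Massey product and a constant term, and its heights are configurations of particles hopping
on the curve by a fixed step. We deduce a characterization of Belavin's $R$-matrix, and we show
that the face models of types $E_6$, $E_7$, $E_8$ have no elliptic deformation of
Andrews-Baxter-Forrester type.
\end{abstract}

\maketitle

\centerline{\sc Introduction}
\bigskip

We study the quantum Yang-Baxter equation (QYBE) in its face form
\begin{equation}\label{QYBE}
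R_1(y,z)R_2(x,z)R_1(x,y)=R_2(x,y)R_1(x,z)R_2(y,z),
\end{equation}
with spectral parameters on an elliptic curve $E=\C/\La$, where $\La=\Z+\Z\tau$.
One is given a set of {\it heights} and a vector bundle $\VV_{ab}$ on $E$ for each pair of
heights. We draw an arrow $a\to b$ when $\VV_{ab}\neq 0$. The resulting quiver is assumed to
be connected, to have at least one arrow, and to have finitely many arrows at each vertex. Put
$$V(x_1,\ldots,x_k)=\bigoplus_{a_0\to a_1\to\cdots\to a_k}
\VV_{a_0a_1,x_1}\ot\cdots\ot\VV_{a_{k-1}a_k,x_k}.$$
A {\it face model} is a meromorphic family of operators $R(x,y):V(x,y)\to V(y,x)$ that
preserves the two ends of a path and satisfies \eqref{QYBE}. Here $R_i$ acts on the arrows
number $i$ and $i+1$. The components of $R$ are maps
$$R^{abc}_d(x,y):\ \VV_{ab,x}\ot\VV_{bc,y}\to\VV_{ad,y}\ot\VV_{dc,x}.$$
We say that $R$ {\it has a simple pole} if it is holomorphic for $x\ne y$ and
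$(x-y)R(x,y)\to\id$ as $x\to y$. We call $R$ {\it skew-invertible} if for all heights $b,d$ the tensor
\begin{equation}\label{skew}
\sum_{a,c}R^{abc}_d(x,y)\in
\Big(\bigoplus_a\Hom(\VV_{ab,x},\VV_{ad,y})\Big)\ot
\Big(\bigoplus_c\Hom(\VV_{bc,y},\VV_{dc,x})\Big)
\end{equation}
is nondegenerate for generic $(x,y)$. This is the invertibility that underlies crossing
symmetry. An isomorphism of face models is a bijection of heights together with isomorphisms of
bundles intertwining the operators $R$.

The elliptic solutions of the classical Yang-Baxter equation were classified by Belavin and
Drinfeld \cite{BD}. On the quantum side there is a long list of examples with a simple pole.
It includes Belavin's vertex model \cite{Bel}, the models of Baxter \cite{Bax},
Andrews-Baxter-Forrester \cite{ABF} and Jimbo-Miwa-Okado \cite{JMO1}, Felder's dynamical
$R$-matrix \cite{F}, Okado's superalgebra models \cite{O}, and the intermediate solutions of
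\cite{LOSZ}. It is natural to ask whether the list is complete, and which graphs can occur.
Trigonometric models are plentiful: Pasquier \cite{Pa1} attached one to every simply laced Dynkin
diagram, and Di Francesco and Zuber \cite{DZ} considered many other graphs. The elliptic versions
that have been found are of type $A$ or are obtained from type $A$ by an orbifold construction.
The closest classification known to us is due to Etingof and Varchenko \cite{EV}. With a spectral
parameter, it assumes the weight structure of the vector representation of $\mathfrak{gl}_N$, a
continuous dynamical parameter and a quasi-classical expansion. So it does not apply to vertex
models, to restricted models or to general graphs.

Our starting point is the work of Polishchuk \cite{P1}, \cite{P2}. He showed that triple Massey
products on curves of genus one solve the associative Yang-Baxter equation (AYBE), and that
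nondegenerate unitary solutions of the AYBE often solve the QYBE
\cite[Theorem 1.4]{P2}. We prove a converse. In a face model with a simple pole, the pole alone
forces the diagonal components to be Massey products. The AYBE then turns the QYBE into a
combinatorial problem, which we solve completely in the skew-invertible case.

The answer is expressed through the following data.

\begin{defi} Fix $\eta\in E\setminus\{0\}$. A {\it configuration} is a subset $S\subset E$ that
meets finitely many cosets of $\Z\eta$, contains none of them, and for which
$$\Out(S)=\{s\in S\ |\ s+\eta\notin S\},\qquad \In(S)=\{s\notin S\ |\ s+\eta\in S\}$$
are finite nonempty sets of the same cardinality.
\end{defi}

Think of $S$ as a set of particles, each of which may hop from $s$ to $s+\eta$ if that site is
empty. We record the number $h(s)$ of hops from each site $s$. More precisely, let $\chi_S$ be the
characteristic function of $S$, and let $Q_S$ be the following quiver. Its vertices are the finitely
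supported functions $h:E\to\Z$, vanishing on the cosets that miss $S$, such that
$$\chi_S(t)-h(t)+h(t-\eta)$$
is the characteristic function of a set $S_h$. For each $s\in\Out(S_h)$ there is an arrow
$h\to h+\delta_s$ with {\it label} $s$. The $\eta$-periodic vertices form a group $Z_S$, which acts
on $Q_S$ by translations. It is trivial if $\eta$ has infinite order. Otherwise it is $\Z^m$,
where $m$ is the number of cosets meeting $S$.

Let $U$ be a stable bundle of rank $n$ on $E$. The stable bundles of the same slope form a family
$(U_s)_{s\in E}$. For $s\ne t$ there is a unique meromorphic family of operators
$$r_{s,t}(x,y):U_{s,x}\ot U_{t,y}\to U_{s,y}\ot U_{t,x}$$
that is holomorphic for $x\neq y$ and satisfies $(x-y)r_{s,t}\to\id$. This is the Massey product of
\cite{P1}, where it is identified with Belavin's $R$-matrix. We write $\si$ for the flip of two
tensor factors.

\begin{thm}\label{main}
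(i) Take a stable bundle $U$, a point $\eta\neq0$, a configuration $S$, a subgroup
$\Ga\subset Z_S$, and numbers $\beta(s,t)$, defined for $s-t\notin\{0,\pm\eta\}$, with
\begin{equation}\label{beta}
\beta(s,t)\beta(t,s)=\wp(\eta)-\wp(s-t).
\end{equation}
Place the bundle $U_s$ on every arrow of $Q_S/\Ga$ with label $s$. On a path with labels $(s,t)$ set
\begin{equation}\label{formula}
R(x,y)=\begin{cases} r_{s,t}(x,y), & t=s\pm\eta,\\
r_{s,t}(x,y)+\beta(s,t)\,\si, & \text{otherwise},\end{cases}
\end{equation}
where $r_{s,t}$ preserves the path and $\si$ replaces it by the path with the same ends and labels
$(t,s)$. Then $R$ is a skew-invertible face model with a simple pole, and
$R(y,x)R(x,y)=\wp(\eta)-\wp(x-y)$.

\noindent
(ii) Every skew-invertible face model with a simple pole is isomorphic to one from (i).
For fixed $U,\eta,S,\Ga$, the models from (i), taken up to rescaling of the bundles on the arrows,
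form a torsor over $\Hom(\bigwedge^2\Ga,\C^*)$.
\end{thm}

For $n=1$ one has $r_{s,t}(x,y)=\phi(x-y,t-s)$, where
$$\phi(v,\la)=\frac{\theta'(0)\theta(v+\la)}{\theta(v)\theta(\la)}$$
is the Kronecker function, and one may take $\beta(s,t)=\phi(\eta,s-t)$.

The examples above fit into the theorem as follows. A single particle gives Belavin's $R$-matrix.
Particles on distinct infinite cosets give Felder's $R$-matrix for $n=1$, and the solutions of
\cite{LOSZ}, \cite{SZ} for $n>1$. Replacing some of these particles by holes in a filled coset gives
the models of \cite{O}. Several particles on one finite coset give, for $n=1$, the restricted models
of \cite{ABF} and \cite{JMO1}. The theorem also produces solutions that we have not seen elsewhere.
Among them are the restricted models with $n>1$, and the model whose heights are pairs of Young
diagrams, for which $S$ consists of two opposite half-lines on different infinite cosets.

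In the usual language of Boltzmann weights the classification has the following consequences.
In (i) the edge spaces are one-dimensional, and $W(a,b,c,d;v)$ denotes the component
$R^{abc}_d(x,y)$, assumed to depend only on $v=x-y\in\C$.

\begin{thm}\label{weights}
(i) Let $W$ be a skew-invertible solution of the QYBE on a connected locally finite quiver $G$
without multiple arrows. Assume that each weight is meromorphic on $\C$ and holomorphic outside
$\La$, that it is multiplied by a constant under each translation by $\La$, and that
$vW(a,b,c,d;v)\to\delta_{bd}$ as $v\to0$. Then $G$ is covered by a quiver $Q_S$, and the pull-back
of $W$ is isomorphic to \eqref{formula} with $n=1$. In particular, the numbers of arrows leaving two
adjacent vertices differ by at most one. If $G$ is the double of a tree, then the tree has no branch
vertex. Thus there is no such solution on $E_6$, $E_7$ or $E_8$.

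\noindent
(ii) Let $R(v)\in\End(\C^N\ot\C^N)$ be a skew-invertible meromorphic solution of the QYBE with one
height, holomorphic outside $\La$, with $vR(v)\to\id$ as $v\to0$. Assume that for every $\om\in\La$
$$R(v+\om)=c_\om(1\ot f_\om)R(v)(f_\om^{-1}\ot1),\qquad [f_\om\ot f_\om,R(v)]=0,$$
for some $c_\om\in\C^*$ and $f_\om\in\operatorname{GL}_N(\C)$. Then $R$ is Belavin's $R$-matrix,
up to a change of trivialization.
\end{thm}

Our method uses the assumption of one simple pole in an essential way. It does not cover the models
of types $B$, $C$, $D$ from \cite{JMO2}, which have two poles, and we do not classify
trigonometric or rational models.

Some of the ingredients are known. The identities of Section \ref{szego-sec} are versions of those in
\cite{P1} and \cite{P2}, and the use of the AYBE to verify a dynamical Yang-Baxter equation appears
in \cite{SZ}. The conditions on labels that we arrive at resemble the homogeneity condition of
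Kleshchev and Ram \cite{KR}. The exchange of spectral and dynamical variables that lies behind
them is related to the Fourier-Mukai functor for elliptic Hecke algebras of Zhao and Zhong \cite{ZZ}.

Here is the plan. Section \ref{szego-sec} collects the properties of the Massey products. In
Section \ref{red-sec} we reduce the QYBE for operators of the form $r+\psi\si$ to conditions on the
numbers $\psi$. Theorem \ref{main}(i) is proved in Section \ref{conf-sec}. In Section
\ref{str-sec} we attach a configuration to an arbitrary skew-invertible model, and in Section
\ref{class-sec} we prove Theorem \ref{main}(ii). Section \ref{weights-sec} contains the proof of
Theorem \ref{weights}.

\section{Szeg\H{o} kernels and the AYBE}\label{szego-sec}

Let $U$ and $W$ be nonzero vector bundles on $E$, and let $\FF=\sHom(U,W)$. We call $U$ and $W$
{\it orthogonal} if $H^*(E,\FF)=0$. By Serre duality this relation is symmetric.

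A family of operators $U_x\ot W_y\to U_y\ot W_x$ is the same thing as a section of
$\FF\boxtimes\FF^*$, where $f\ot g$ acts by $u\ot w\mapsto g(w)\ot f(u)$. For $x=y$ the identity
operator corresponds to the canonical element of $\FF_x\ot\FF_x^*$. We call a meromorphic family
$r(x,y)$ a {\it Szeg\H{o} kernel} for $(U,W)$ if it is holomorphic for $x\ne y$ and
$(x-y)r(x,y)\to\id$.

\begin{lem}\label{szego}
A Szeg\H{o} kernel for $(U,W)$ exists if and only if $U$ and $W$ are orthogonal. It is then unique,
and we denote it by $r_{U,W}$. It satisfies
\begin{equation}\label{antisym}
\si\, r_{U,W}(x,y)=-r_{W,U}(y,x)\,\si .
\end{equation}
If $f:U\to U'$ is a morphism of bundles orthogonal to $W$, then
\begin{equation}\label{natural}
(f_y\ot1)\,r_{U,W}(x,y)=r_{U',W}(x,y)\,(f_x\ot1),
\end{equation}
and similarly in the second argument.
\end{lem}

\begin{proof}
Let $r$ be a Szeg\H{o} kernel and let $f\in H^0(\FF)$. For fixed $x$, pairing $r(x,y)$ with $f(y)$
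gives an elliptic function of $y$ with values in $\FF_x$. Its only possible pole is $y=x$, with
residue $-f(x)$. Hence $f(x)=0$, and so $H^0(\FF)=0$. Exchanging $x$ and $y$ gives $H^0(\FF^*)=0$,
that is, $H^1(\FF)=0$.

Conversely, if $H^*(\FF)=0$, then $H^*(\FF\boxtimes\FF^*)=0$. So the residue along the diagonal
$\Delta$ is an isomorphism $H^0(\FF\boxtimes\FF^*(\Delta))\to H^0(\FF\ot\FF^*)$. This gives existence
and uniqueness. In each of \eqref{antisym} and \eqref{natural} the two sides have the same residue.
Their difference is therefore holomorphic, and it vanishes by the K\"unneth formula.
\end{proof}

For fixed $y$, the kernel is obtained by inverting the residue map $H^0(\FF(y))\to\FF_y$ and then
evaluating at $x$. Thus it is the Massey product of \cite[Theorem 2.1]{P2}.

For $\la\in\C$ let $L_\la$ be the flat line bundle with multipliers $1$ and $\exp(-2\pi i\la)$ along
the periods $1$ and $\tau$. We use the following results of Atiyah \cite{At}. A bundle on $E$ is
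stable if and only if its only endomorphisms are scalars. If $U$ is stable of rank $n$, then every
stable bundle of the same slope has the form $U_s=U\ot L_{s/n}$, and $U_s\simeq U_t$ if and only if
$s-t\in\La$. Finally,
\begin{equation}\label{atiyah}
\sHom(U_s,U_t)\simeq\bigoplus_{\la\in E,\ n\la=t-s}L_\la .
\end{equation}
We fix a lift to $\C$ of each $s\in E$. For $s\neq t$ in $E$, the bundles $U_s$ and $U_t$ are
orthogonal, and we write $r_{s,t}$ for their Szeg\H{o} kernel.

\begin{lem}\label{square}
(i) The kernel $r_{s,t}$ depends meromorphically on $s,t\in\C$, and $(t-s)r_{s,t}\to\si$ as $t\to s$.

\noindent (ii) One has $r_{s,t}(y,x)\,r_{s,t}(x,y)=\wp(s-t)-\wp(x-y)$.
\end{lem}

\begin{proof}
View $r_{s,t}$ as a section of $\FF\boxtimes\FF^*$, where $\FF$ is the bundle \eqref{atiyah}. By
uniqueness it is diagonal with respect to that decomposition, with entry $\phi(x-y,\la)$ on $L_\la$.

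As $t\to s$, only the entry with $\la=(t-s)/n$ is singular, and it behaves as $n/(t-s)$. The
corresponding summand is spanned by the identity of $U$, whose dual under the trace pairing is
$\id/n$. Since $\id\ot\id$ acts as $\si$, we get (i).

In local trivializations write $r_{s,t}(x,y)=(x-y)^{-1}+A(x,y)$, with $A$ holomorphic. Since
$A(y,x)-A(x,y)$ vanishes on the diagonal, the product in (ii) plus $\wp(x-y)$ is a holomorphic
section of $\sEnd(U_s)\boxtimes\sEnd(U_t)$. So it is a constant scalar, which we find by taking
traces. The trace of the product is the contraction of the two sections of $\FF\boxtimes\FF^*$,
namely
$$\sum_{n\la=t-s}\phi(x-y,\la)\phi(y-x,\la)=\sum_{n\la=t-s}\big(\wp(\la)-\wp(x-y)\big)
=n^2\big(\wp(t-s)-\wp(x-y)\big).$$
Here we used the classical identities $\phi(v,\la)\phi(-v,\la)=\wp(\la)-\wp(v)$ and
$\sum_{n\la=u}\wp(\la)=n^2\wp(u)$.
\end{proof}

On a triple tensor product we write $r_i$ and $\si_i$ for the Szeg\H{o} kernel and the flip acting in
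the factors $i$ and $i+1$. The operator $r_i$ exchanges the two points and keeps the two labels in
place, while $\si_i$ exchanges both. So in a product of such operators all labels and arguments are
determined by the space on which the product acts, and we omit them.

\begin{lem}\label{cubic}
Consider operators on $U_{s,x}\ot U_{t,y}\ot U_{w,z}$, where $s\ne t$ and $t\ne w$. If $s\ne w$, then
\begin{equation}\label{AYBE}
r_1r_2\si_1+\si_1r_2r_1=r_2\si_1r_2,\qquad r_2r_1\si_2+\si_2r_1r_2=r_1\si_2r_1,
\end{equation}
\begin{equation}\label{rrr}
r_1r_2r_1-r_2r_1r_2=\big(\wp(s-t)-\wp(t-w)\big)\,r_{13},
\end{equation}
where $r_{13}=\si_1r_2\si_1=\si_2r_1\si_2$. If $s=w$, then
\begin{equation}\label{sts}
r_1r_2r_1-r_2r_1r_2=\wp'(t-s)\,\si_1\si_2\si_1 .
\end{equation}
\end{lem}

\begin{proof}
Let $s\neq w$. In each identity the difference of the two sides is a meromorphic section of an
external product of three bundles on $E^3$. It has at most simple poles, along $x=y$, $y=z$ and
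$x=z$. The bundle in the variable $x$ is $\sHom(U_s,U_w)$ or $\sHom(U_s,U_t)$, which has no sections.
So it is enough to check that the three residues vanish.

Along $x=y$, exactly two terms have a pole, and their residues cancel. For example, in the first
identity of \eqref{AYBE} they are $\si_1r_2(x,z)$ and $\si_1r_2(y,z)$. The same happens along $y=z$.
Along $x=z$ the residues in \eqref{AYBE} are
$$r_1(y,x)\si_1+\si_1r_1(x,y)\quad\text{and}\quad r_2(x,y)\si_2+\si_2r_2(y,x).$$
Both vanish by \eqref{antisym}. The residue of the left side of \eqref{rrr} along $x=z$ is
$$r_1(y,x)r_1(x,y)-r_2(x,y)r_2(y,x)=\wp(s-t)-\wp(t-w),$$
by Lemma \ref{square}(ii). This is also the residue of the right side.

To get \eqref{sts}, let $w\to s$ in \eqref{rrr} and use Lemma \ref{square}(i).
\end{proof}

The identities \eqref{AYBE} are the AYBE in braid notation, and \eqref{rrr} is a case of
\cite[Lemma 1.6]{P2}. We also need a matrix version of the nonvanishing of the elliptic Cauchy
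determinant.

\begin{lem}\label{cauchy}
Let $A$ and $B$ be disjoint finite subsets of $E$ of the same cardinality. Then for generic $(x,y)$
the tensor
$$\sum_{s\in A,\,t\in B}r_{s,t}(x,y)\in\Big(\bigoplus_{s\in A}\Hom(U_{s,x},U_{s,y})\Big)\ot
\Big(\bigoplus_{t\in B}\Hom(U_{t,y},U_{t,x})\Big)$$
is nondegenerate.
\end{lem}

\begin{proof}
The two spaces have the same dimension. Let $(\xi_t)_{t\in B}$ be a functional on the second space
whose contraction with the tensor is zero. For $\la\in E$ let $f(\la)$ be the sum over $t\in B$ of the
contractions of $\xi_t$ with $r_{U\ot L_\la,U_t}(x,y)$. Then $f$ is a meromorphic section of
$\Hom(U_x,U_y)\ot\PP_x^{-1}\ot\PP_y$. Here $\PP_x$ is the restriction of the Poincar\'e bundle, that
is, the line bundle on $E$ with fibers $L_{\la,x}$.

By Lemma \ref{square}(i) and \eqref{natural}, $f$ has at most simple poles, at the points with
$n\la\in B$. The polar part at a point with $n\la=t$ vanishes only if $\xi_t=0$, because $\si$ is a
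nondegenerate tensor. By assumption, $f(\la)=0$ whenever $n\la\in A$. So the entries of $f$ are
holomorphic sections of the degree zero line bundle
$$\PP_x^{-1}\ot\PP_y\,(n^*B-n^*A).$$
This bundle is nontrivial for generic $x-y$. Hence $f=0$, and all the $\xi_t$ vanish.
\end{proof}

\section{The QYBE on labelled quivers}\label{red-sec}

By a {\it labelled quiver} we mean a locally finite quiver without multiple arrows, whose arrows carry
labels in $E$ subject to the following rule. Two distinct arrows with a common source, two distinct
arrows with a common target, and two consecutive arrows always have different labels. In particular,
a path is determined by its source and its sequence of labels.

Let $p$ be a path of length two with labels $(s,t)$. If there is a path with the same ends and
labels $(t,s)$, we denote it by $\ov p$ and say that $p$ and $\ov p$ form a {\it square}.

Place $U_s$ on each arrow with label $s$. Choose numbers $\psi(p)$, with $\psi(p)=0$ if $p$ is not in
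a square. Define $R$ on the summand belonging to $p$ by
\begin{equation}\label{ansatz}
R(x,y)=r_{s,t}(x,y)+\psi(p)\,\si,
\end{equation}
where the second term takes values in the summand belonging to $\ov p$. Set
$$c(p)=\wp(s-t)+\psi(p)\psi(\ov p),$$
omitting the second term if $\ov p$ does not exist. By \eqref{antisym} and Lemma \ref{square}(ii),
on the summand belonging to $p$ we have
\begin{equation}\label{unitarity}
R(y,x)R(x,y)=c(p)-\wp(x-y).
\end{equation}
For $i=1,2$ let $\psi_i$ be the operator on the span of the paths of length three that replaces the
subpath $p$ formed by the arrows $i$ and $i+1$ with $\psi(p)\ov p$.

\begin{prop}\label{reduction}
The operator \eqref{ansatz} satisfies the QYBE if and only if the following holds for each path of
length three. Let $(s,t,w)$ be its labels, and let $p',p''$ be its first and last subpaths of length
two.

\noindent (a) If $s\ne w$, then $c(p')=c(p'')$.

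\noindent (b) If $s\neq w$, then $\psi_1\psi_2\psi_1=\psi_2\psi_1\psi_2$ on this path.

\noindent (c) If $s=w$, then $\wp'(t-s)=0$.

\noindent In case (c) neither $p'$ nor $p''$ is in a square, so again $c(p')=c(p'')$.
\end{prop}

\begin{proof}
Let $s=w$. A square on $p'$ or $p''$ would produce two consecutive arrows with label $s$, so there is
no such square. The QYBE on this path reads $r_1r_2r_1=r_2r_1r_2$, which is (c) by \eqref{sts}.

Let $s\ne w$. Expand both sides of \eqref{QYBE}, and sort the terms by the final order of the three
labels. Different orders give different paths, so we obtain six equations.

For the original order the equation is
$$r_1r_2r_1+\psi(p')\psi(\ov{p'})\,\si_1r_2\si_1=r_2r_1r_2+\psi(p'')\psi(\ov{p''})\,\si_2r_1\si_2 .$$
By \eqref{rrr} it is equivalent to (a).

For the orders $(t,s,w)$ and $(s,w,t)$ we get the two identities \eqref{AYBE}, multiplied by
$\psi(p')$ and by $\psi(p'')$. For the two cyclic permutations we get the evident identities
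$r_1\si_2\si_1=\si_2\si_1r_2$ and $\si_1\si_2r_1=r_2\si_1\si_2$. In each of them the two sides are
multiplied by the same product of two numbers $\psi$. So these four equations always hold.

For the order $(w,t,s)$ the equation is (b).
\end{proof}

\section{Solutions associated with configurations}\label{conf-sec}

Fix $\eta$ and a configuration $S$. The arrows of $Q_S$ leaving $h$ have labels $\Out(S_h)$, and
those entering $h$ have labels $\In(S_h)$. The arrow with label $s$ moves a particle from $s$ to
$s+\eta$.

Take a collection of arrows at $h$, incoming or outgoing, in which no two labels differ by $\pm\eta$.
The corresponding moves involve disjoint pairs of sites, so these arrows span a cube in $Q_S$. This
applies to any collection of outgoing arrows and to any collection of incoming arrows. Filling in all
these cubes, we obtain a cube complex $K_S$, on which $Z_S$ acts freely.

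\begin{lem}\label{contractible}
The complex $K_S$ is contractible.
\end{lem}

\begin{proof}
We use the Morse theory of Bestvina and Brady \cite{BB} for the function $|h|=\sum_t|h(t)|$. This
function is affine on each cube and nonconstant on each edge. Call an arrow at $h$ {\it descending} if
$|\cdot|$ is smaller at its other end. The descending arrows are the incoming ones with a label $t$
such that $h(t)>0$, and the outgoing ones with a label $t$ such that $h(t)<0$. We have
$|h(t)-h(t-\eta)|\le1$ for all $t$. So labels of these two kinds cannot differ by $\pm\eta$, and all
the descending arrows at $h$ span one cube.

We claim that every $h\neq0$ has a descending arrow. Suppose that $\max h>0$, the case $\min h<0$
being symmetric. Take a maximal string $t,t+\eta,\ldots,t+j\eta$ on which $h$ attains its maximum.
If the string is not a whole coset, then $t\notin S_h$ and $t+(j+1)\eta\in S_h$. If it is a whole
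coset, then $S_h$ agrees with $S$ on it, and so meets it in a proper nonempty subset. In both cases
the string contains a point of $\In(S_h)$, which proves the claim.

Now build $K_S$ from the vertex $0$ by adding the vertices in order of increasing $|h|$. Each new
vertex $h$ adds one cube of positive dimension, attached along the union of its facets that do not
contain $h$. That union is a deformation retract of the cube. So every stage is contractible, and
therefore $K_S$ is contractible.
\end{proof}

Consider the divisor
$$D(S)=\sum_{s\in\Out(S)}[s]-\sum_{s\in\In(S)}[s].$$
Its coefficient at $t$ is $\chi_S(t)-\chi_S(t+\eta)$. Hence the move with label $s$ changes it by
\begin{equation}\label{root}
-2[s]+[s+\eta]+[s-\eta].
\end{equation}
Since $Q_S$ is connected, it follows that $|\Out(S_h)|=|\In(S_h)|$ for all $h$.

\begin{proof}[Proof of Theorem \ref{main}(i)]
The quiver $Q_S/\Ga$ is labelled. It has no multiple arrows, since $\delta_s-\delta_t\notin Z_S$ for
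$s\neq t$.

Consider a path with labels $(s,t)$ starting at $h$. If $t\ne s\pm\eta$, the two moves commute, so
the path is in a square. If $t=s\pm\eta$, then $t\notin\Out(S_h)$, so it is not. Thus
\eqref{formula} has the form \eqref{ansatz}, and by \eqref{beta} we have $c(p)=\wp(\eta)$ for all $p$.
This gives condition (a) of Proposition \ref{reduction}, and \eqref{unitarity} gives the unitarity
relation.

Both sides of condition (b) vanish if two of the labels $s,t,w$ differ by $\pm\eta$. Otherwise both
have coefficient $\beta(s,t)\beta(s,w)\beta(t,w)$.

Suppose that a path has labels $(s,t,s)$. The middle move must both fill the site $s$ and vacate the
site $s+\eta$. So $t=s-\eta=s+\eta$. Then $2\eta=0$ and $\wp'(t-s)=0$, which is condition (c).
Hence $R$ satisfies the QYBE.

For $b=d$ the tensor \eqref{skew} is nondegenerate by Lemma \ref{cauchy}. Let $b\ne d$. Each pair of
arrows $a\to b$, $a\to d$ extends to exactly one square, and so does each pair $b\to c$, $d\to c$.
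So \eqref{skew} is a block matrix with exactly one nonzero block in each row and each column. These
blocks are nonzero multiples of $\si$, which is a nondegenerate tensor.
\end{proof}

\begin{rems}
1. The equality $|\Out(S)|=|\In(S)|$ was used only for skew-invertibility. If $S$ is a single
half-line, then \eqref{formula} is a solution of the QYBE on the lattice of Young diagrams, and it is
not skew-invertible.

\noindent
2. For $2\eta\ne0$ the proof of the QYBE used only \eqref{antisym}, \eqref{AYBE}, \eqref{rrr} and the
evenness of $\wp$. By \cite[Theorem 0.1 and Lemmas 1.6, 1.7]{P2}, the same identities hold for the
trigonometric solution of the AYBE attached to any associative BD-structure, with $\wp$ replaced by
its trigonometric degeneration. So \eqref{formula} also gives a trigonometric face model for each such
structure and each configuration in $\C/2\pi i\Z$.
\end{rems}

\section{The configuration of a skew-invertible model}\label{str-sec}

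In this section and the next, $R$ is an arbitrary skew-invertible face model with a simple pole, and
$Q$ is its quiver.

\begin{lem}\label{shape}
There exist a stable bundle $U$, a structure of labelled quiver on $Q$, and an isomorphism of the
bundle on each arrow with $U_s$, where $s$ is the label, such that $R$ has the form \eqref{ansatz}.
Moreover:

\noindent (i) each vertex has the same positive number of incoming and of outgoing arrows;

\noindent (ii) any two distinct arrows with a common source, or with a common target, are sides of a
square;

\noindent (iii) $\psi(p)\neq0$ whenever $p$ is in a square.
\end{lem}

\begin{proof}
The component $R^{abc}_b$ is a Szeg\H{o} kernel for $(\VV_{ab},\VV_{bc})$. By Lemma \ref{szego}, the
bundles on consecutive arrows are orthogonal, and $R^{abc}_b=r_{\VV_{ab},\VV_{bc}}$.

Consider \eqref{skew} with $b=d$. Its two factors have the same dimension, so a vertex has an incoming
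arrow if and only if it has an outgoing one. By connectedness every vertex has both.

Let $f:\VV_{ab}\to\VV_{a'b}$ be a morphism. Contracting \eqref{skew} with a functional on the second
factor gives a collection of maps $\xi_a\in\Hom(\VV_{ab,x},\VV_{ab,y})$. By \eqref{natural} they
satisfy
$$f_y\,\xi_a=\xi_{a'}f_x .$$
For generic $(x,y)$, nondegeneracy shows that every collection $(\xi_a)$ arises in this way. Hence
$f=0$ if $a\ne a'$, and $f$ is a scalar if $a=a'$. So the bundles on the arrows entering $b$ are
stable and pairwise nonisomorphic. The same argument applies to the arrows leaving $b$.

Orthogonal bundles have equal slopes, by Riemann-Roch. Since $Q$ is connected, all the $\VV_{ab}$ have
the same slope, so each of them is isomorphic to some $U_s$. This makes $Q$ a labelled quiver.
Comparing the dimensions of the two factors in \eqref{skew} for $b=d$ now gives (i).

For $d\ne b$ the component $R^{abc}_d$ has zero residue. So it is a holomorphic section of
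$$\sHom(\VV_{ab},\VV_{dc})\boxtimes\sHom(\VV_{bc},\VV_{ad}).$$
It therefore vanishes unless the two paths form a square, and then it is a constant multiple of $\si$.
This proves \eqref{ansatz}.

Finally, consider \eqref{skew} with $b\ne d$. Its rows are indexed by the pairs of arrows $a\to b$,
$a\to d$, and its columns by the pairs $b\to c$, $d\to c$. Each such pair lies in at most one square,
and only squares contribute. No row or column can vanish, which gives (ii) and (iii).
\end{proof}

\begin{lem}\label{eta}
There is a point $\eta\in E\setminus\{0\}$ with the following properties. A path $p$ with labels
$(s,t)$ is in a square if and only if $t\ne s\pm\eta$, and then
$$\psi(p)\psi(\ov p)=\wp(\eta)-\wp(s-t).$$
If $2\eta\ne0$, then no path has labels $(s,t,s)$.
\end{lem}

\begin{proof}
By Proposition \ref{reduction}, $c(p')=c(p'')$ whenever the last arrow of $p'$ is the first arrow of
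$p''$. Every arrow can be continued in both directions. So all the paths of length two containing a
given arrow have the same value of $c$. Consecutive arrows give the same value. Hence so do any two
arrows at a common vertex, and $c$ is constant because $Q$ is connected.

Write $c=\wp(\eta)$. If $p$ is not in a square, then $\wp(s-t)=\wp(\eta)$. If it is, then
$\wp(s-t)\neq\wp(\eta)$ by Lemma \ref{shape}(iii). This proves the first assertion. For a path with
labels $(s,t,s)$, Proposition \ref{reduction} gives $t=s\pm\eta$ and $\wp'(\eta)=0$, so $2\eta=0$.
\end{proof}

For a height $a$ let $\Out(a)$ and $\In(a)$ be the sets of labels of the outgoing and the incoming
arrows. They are disjoint. So the divisor
$$D(a)=\sum_{s\in\Out(a)}[s]-\sum_{s\in\In(a)}[s]$$
has all its coefficients in $\{0,\pm1\}$.

\begin{prop}\label{particles}
For each height $a$ there is a unique configuration $S(a)$ with $D(S(a))=D(a)$. If $a\to b$ is an
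arrow with label $s$, then $S(b)$ is obtained from $S(a)$ by moving a particle from $s$ to $s+\eta$.
\end{prop}

\begin{proof}
Let $a\to b$ have label $s$. By Lemmas \ref{shape}(ii) and \ref{eta},
$$\Out(b)\setminus\{s\pm\eta\}=\Out(a)\setminus\{s\},\qquad
\In(a)\setminus\{s\pm\eta\}=\In(b)\setminus\{s\}.$$
Put $A=\Out(b)\cap\{s\pm\eta\}$ and $B=\In(a)\cap\{s\pm\eta\}$. Then
$$|\Out(b)|=|\Out(a)|-1+|A|,\qquad |\In(b)|=|\In(a)|+1-|B|.$$
So $|A|+|B|=2$ by Lemma \ref{shape}(i). If $2\eta\ne0$, then $A$ and $B$ are disjoint, since a common
element $t$ would give a path with labels $(t,s,t)$. If $2\eta=0$, then $A=B=\{s+\eta\}$. In both
cases
\begin{equation}\label{step}
D(b)=D(a)-2[s]+[s+\eta]+[s-\eta].
\end{equation}

Next we show that the nonzero coefficients of $D(a)$ alternate in sign along every coset of $\Z\eta$,
cyclically if the coset is finite. Suppose that for some $a$, $s$ and $k\ge1$ the points $s$ and
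$s+k\eta$ lie in $\Out(a)$, while $D(a)$ vanishes at $s+j\eta$ for $0<j<k$. Choose such a triple with
$k$ minimal. Let $\ell$ be the order of $\eta$, so that $k\le\ell\le\infty$.

We have $k\geq2$, because the labels of two arrows leaving $a$ do not differ by $\eta$, by Lemmas
\ref{shape}(ii) and \ref{eta}. Let $a\to b$ be the arrow with label $s$, and apply \eqref{step}.
\begin{itemize}
\item If $\ell>k+1$, then $(b,s+\eta,k-1)$ is another such triple.
\item If $\ell=k+1$, or if $\ell=k=2$, then $D(b)$ has coefficient $2$ at $s-\eta$.
\item If $\ell=k>2$, then $(b,s+\eta,k-2)$ is another such triple.
\end{itemize}
Each case is a contradiction. Two successive points of $\In(a)$ are excluded in the same way, by
following an arrow backwards.

It follows that on each coset where $D(a)\ne0$ there is a unique function $\chi$ with values in
$\{0,1\}$ such that $\chi(t)-\chi(t+\eta)$ is the coefficient of $D(a)$ at $t$. This function is not
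constant. Setting $\chi=0$ on the other cosets, we obtain $S(a)$. The last assertion follows by
comparing \eqref{step} with \eqref{root}.
\end{proof}

\section{Classification of elliptic face models}\label{class-sec}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Fix a height $a_0$ and put $S=S(a_0)$. Two vertices of $Q_S$ have the same set $S_h$ if and only if
they differ by an element of $Z_S$. So the vertices of $Q_S/Z_S$ are the configurations that can be
reached from $S$. By Proposition \ref{particles}, the map $a\mapsto S(a)$ is a covering of quivers
$Q\to Q_S/Z_S$ that preserves labels.

By Lemma \ref{shape}(ii), the boundary of every square of $K_S/Z_S$ lifts to a closed loop in $Q$.
Hence $Q$ is the $1$-skeleton of a connected covering of $K_S/Z_S$. By Lemma \ref{contractible}, this
covering is $K_S/\Ga$ for a subgroup $\Ga\subset Z_S$. Thus $Q=Q_S/\Ga$.

Choose any numbers $\beta(s,t)$ satisfying \eqref{beta}. For a path $p$ with labels $(s,t)$ that lies
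in a square, put $\varepsilon(p)=\psi(p)/\beta(s,t)$. By Lemma \ref{eta},
$\varepsilon(p)\varepsilon(\ov p)=1$. So $\varepsilon$ is a cellular $2$-cochain on $K_S/\Ga$ with
values in $\C^*$.

Condition (b) of Proposition \ref{reduction} equates the product of $\psi$ over three faces of a
$3$-cube with its product over the other three faces. The numbers $\beta$ satisfy the same equation,
so $\varepsilon$ is a cocycle. Rescaling the bundles on the arrows does not affect the terms
$r_{s,t}$, and it multiplies $\varepsilon$ by an arbitrary coboundary. So $R$ is determined, up to such
rescaling, by the class of $\varepsilon$ in
$$H^2(K_S/\Ga,\C^*)=H^2(\Ga,\C^*)=\Hom(\textstyle\bigwedge^2\Ga,\C^*).$$

It remains to show that every class has a representative depending only on the labels. Such a
representative can be absorbed into $\beta$, and then both assertions of (ii) follow.

We may assume that $\eta$ has finite order $\ell$, since otherwise $\Ga$ is trivial. Let
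$C_1,\ldots,C_m$ be the cosets meeting $S$. The formula $h\mapsto(\sum_{t\in C_i}h(t))_i$ defines a map
$$K_S/\Ga\to\mathbb{R}^m/\ell\Ga .$$
Both spaces are aspherical and the map is an isomorphism on $\pi_1$, so it is a homotopy equivalence.
Every class in $H^2(\mathbb{R}^m/\ell\Ga,\C^*)$ is obtained by exponentiating the periods of a constant
complex $2$-form. The integral of such a form over the image of a square with labels $(s,t)$ depends
only on the cosets of $s$ and $t$. This gives the required representative.
\end{proof}

\section{Boltzmann weights}\label{weights-sec}

For solutions depending on $v=x-y$, the QYBE takes the form
\begin{equation}\label{diff}
R_1(u)R_2(u+v)R_1(v)=R_2(v)R_1(u+v)R_2(u).
\end{equation}
To apply Theorem \ref{main} we have to produce bundles on the arrows. In general this requires
passing to a covering of the quiver.

\begin{proof}[Proof of Theorem \ref{weights}(i)]
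As in Lemma \ref{shape}, skew-invertibility shows that every vertex of $G$ has incoming and outgoing
arrows. Fix $\om\in\{1,\tau\}$. For a nonzero weight $W(a,b,c,d;v)$ let $m(a,b,c,d)$ be its multiplier
under $v\mapsto v+\om$. The residue of $R$ at $\om$ is the diagonal operator $M$ with entries
$M(a,b,c)=m(a,b,c,b)$. The residues of \eqref{diff} at $u=\om$ and at $v=\om$ give
\begin{align*}
R_2(v)^{-1}M_1R_2(v+\om)&=R_1(v+\om)M_2R_1(v)^{-1},\\
R_2(v+\om)M_1R_2(v)^{-1}&=R_1(v)^{-1}M_2R_1(v+\om).
\end{align*}
These operators act on paths $(a,b,c,e)$. The left sides do not change $b$, and the right sides do not
change $c$. So all four operators are diagonal.

Clear the inverses and compare diagonal entries. This shows that each of the four operators has entry
$M(a,b,c)M(b,c,e)$ on the path $(a,b,c,e)$. Now compare the remaining entries. For a nonzero weight
$W(a,b,c,d;v)$ and any arrows $a'\to a$, $c\to e$, we obtain
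\begin{align*}
m(a,b,c,d)&=\frac{M(a',a,b)M(a,b,c)}{M(a',a,d)}=\frac{M(a',a,d)M(a,d,c)}{M(a',a,b)}\\
&=\frac{M(a,d,c)M(d,c,e)}{M(b,c,e)}.
\end{align*}

By skew-invertibility, for any arrows $a\to b$ and $a\to d$ there is a nonzero weight $W(a,b,c,d;v)$.
The first equality then shows that $M(a',a,b)/M(a',a,d)$ does not depend on $a'$. Hence
$M(a,b,c)=p(a,b)q(b,c)$ for some $\C^*$-valued functions $p$ and $q$ on the arrows. With $g=pq$ the
three formulas become
\begin{equation}\label{mult}
m(a,b,c,d)=\frac{g(a,b)q(b,c)}{q(a,d)}=\frac{g(a,d)q(d,c)}{q(a,b)}=\frac{p(a,d)g(d,c)}{p(b,c)} .
\end{equation}
The first and third expressions give
\begin{equation}\label{closed}
g(a,b)g(b,c)=g(a,d)g(d,c)
\end{equation}
whenever the weight is nonzero.

Taking both values of $\om$, we regard $q$ and $g$ as functions with values in $\Hom(\La,\C^*)$.
Consider the covering of $G$ with vertices $(a,\kappa)$, where $\kappa\in\Hom(\La,\C^*)$, and arrows
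$$(a,\kappa)\to(b,\kappa\, g(a,b)).$$
On this arrow place the flat line bundle with multiplier $\kappa\, q(a,b)$.

By \eqref{closed} the weights lift to the covering. The second and the first expression in
\eqref{mult} say that $W(a,b,c,d;x-y)$ has the correct multipliers in $x$ and in $y$, respectively.
So on a connected component of the covering we obtain a face model with a simple pole. Each tensor
\eqref{skew} for $G$ splits into the direct sum of such tensors for the covering, according to the
value of $g(a,d)/g(a,b)$. Hence the lifted model is skew-invertible. Theorem \ref{main}(ii) now gives
the first assertion.

The second assertion follows from the formula $|\Out(b)|=|\Out(a)|-1+|A|$ in the proof of
Proposition \ref{particles}, since $|A|\le2$.

Finally, let $G$ be the double of a tree, and suppose that a vertex $a$ has three distinct neighbours
$b,d,d'$. Lift the arrows from $a$ to these neighbours to arrows with a common source in $Q_S$, and let
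$s,t,t'$ be their labels. The arrows with labels $s$ and $t$ are sides of a square. The fourth vertex of
this square lies over a common neighbour of $b$ and $d$, which must be $a$. So the lift of $b\to a$ that
follows the arrow with label $s$ has label $t$. By the same argument it has label $t'$. This
contradicts $t\ne t'$.
\end{proof}

\begin{rem}
Pasquier's trigonometric models on Dynkin diagrams are skew-invertible, and this condition is open.
So Theorem \ref{weights}(i) rules out deformations of the $E_6$, $E_7$, $E_8$ models in which every
weight is a single quotient of theta functions of order one, as it is in \cite{ABF}. The elliptic
$D_n$ models of \cite{Pa2} are orbifolds of type $A$ models and do not satisfy this hypothesis. Their
weights at the fork are sums of two such quotients, and a period interchanges the two ends of the fork.
That mechanism needs two vertices with the same neighbours, and $E_6$, $E_7$, $E_8$ have no such pair.
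\end{rem}

\begin{proof}[Proof of Theorem \ref{weights}(ii)]
Compute the residue of $R$ at $1+\tau$ by applying the two translations in both orders. This shows
that $f_1f_\tau=\exp(2\pi i\mu)f_\tau f_1$ for some $\mu\in\mathbb{Q}$. Hence the multipliers $f_1$ and
$\exp(2\pi i\mu x)f_\tau$ define a bundle $\VV$ of rank $N$ on $E$. Let $L$ be the flat line bundle with
multipliers $c_1$ and $c_\tau$.

Take $\Z$ as the set of heights, with the bundle $\VV\ot L^j$ on the arrow $j\to j+1$. The two
assumptions on $R$ say that $R(x-y)$ is a face model with a simple pole for these data, and this model
is skew-invertible. Its quiver has no squares. By Lemma \ref{shape}, the bundle $\VV$ is stable and
$R=r_{\VV,\VV\ot L}$. This is Belavin's $R$-matrix, by \cite[Section 2]{P1}.
\end{proof}

\end{document}
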